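\documentclass[11pt]{amsart}

\usepackage{mathtools,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[A sharp isoperimetric inequality for weighted cycles]{A sharp isoperimetric inequality\\ for weighted cycles in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

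\begin{abstract}
We show that an $m$-cycle in a Cartan-Hadamard manifold, with $m\geq2$ and coefficients in any normed abelian group, has filling mass at most the Euclidean isoperimetric constant times the $L^{m/(m+1)}$ quasi-norm of its multiplicity. Equality occurs only for boundaries of flat balls. We also obtain the sharp inequality for a negative upper curvature bound. These results strengthen Almgren's optimal isoperimetric inequality, already in Euclidean space, and extend the recently proved Cartan-Hadamard conjecture to nonorientable minimizers and soap films with junctions.
\end{abstract}

\subjclass[2020]{Primary 53C20, 49Q15; Secondary 49Q20, 46E35}
\keywords{Filling inequality, Cartan-Hadamard conjecture, flat chains, soap films, varifolds, sharp Sobolev inequality.}

\maketitle

\section{Introduction}

Let $M^n$ be a \emph{Cartan-Hadamard manifold}, that is, a complete and simply connected Riemannian manifold with sectional curvature $K\leq 0$. Let $G$ be an abelian group with a complete norm $|\cdot|$. A \emph{Lipschitz $m$-cycle} in $M$ is a finite sum $T$ of embedded Lipschitz $m$-simplices, with coefficients in $G$, whose boundary vanishes. After overlapping simplices are added up, $T$ is given by an oriented rectifiable set $\Gamma\subset M$ and a \emph{multiplicity} $\theta\colon\Gamma\to G\setminus\{0\}$. Its \emph{mass} and \emph{filling mass} are
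$$
\Mass(T)\coloneqq\int_\Gamma|\theta|\,d\HH^m,\qquad\quad \Fill(T)\coloneqq\inf\{\Mass(S) : \partial S=T\},
$$
where $S$ ranges over compactly supported rectifiable $(m+1)$-chains with coefficients in $G$. We write $|S^m|$ for the area of the unit sphere, and set
$$
\gamma_m\coloneqq\frac{1}{(m+1)|S^m|^{1/m}}.
$$
Thus a ball in $\R^{m+1}$ with perimeter $A$ has volume $\gamma_mA^{(m+1)/m}$.

\begin{thm}\label{thm:main}
Let $T\neq0$ be a Lipschitz $m$-cycle in a Cartan-Hadamard manifold, with $m\geq2$ and coefficients in $G$. Then
\begin{equation}\label{eq:main}
\Fill(T)\leq\gamma_m\left(\int_\Gamma|\theta|^{\frac{m}{m+1}}\,d\HH^m\right)^{\frac{m+1}{m}}.
\end{equation}
If equality holds, then up to a null set $|\theta|$ is constant and $\Gamma$ is the boundary of a totally geodesic Euclidean $(m+1)$-ball.
\end{thm}

This is the flat case of Theorem \ref{thm:main2}, which applies when $K\leq k\leq0$. There each point of $\Gamma$ is compared with a sphere of its own radius in the space form of curvature $k$, and the only requirement is that the resulting fractions of spheres add up to at most one. The proof follows the scheme of Almgren \cite{almgren1986}. A counterexample leads to an extremal cycle, which has bounded mean curvature once it is weighted by a suitable concave function of $|\theta|$. The weight cannot be controlled. However, we show in Proposition \ref{prop:willmore} that the integral of the $m$th power of the mean curvature, taken with respect to the \emph{unweighted} Hausdorff measure, is at least that of a sphere whatever the weight may be. This gives a contradiction. No regularity theory or induction on dimension is needed.

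For $G=\Z$ and $m=n-1$, inequality \eqref{eq:main} contains the \emph{Cartan-Hadamard conjecture}, which says that domains in $M$ satisfy the Euclidean isoperimetric inequality. The conjecture was proved for $n\leq4$ by Weil, Kleiner, and Croke \cite{weil1926,kleiner1992,croke1984}, for small perturbations of the Euclidean ball by Ghomi and Stavroulakis \cite{ghomi-stavroulakis}, and for $n\leq9$ by Chen, Ghomi, and Wang \cite{cgw1,cgw2}. It has now been settled in all dimensions, and for all $k\leq0$, by OpenAI \cite{openai1}; see also \cite{agnoletto}. In higher codimension, the inequality
\begin{equation}\label{eq:almgren}
\Fill(T)\leq\gamma_m\Mass(T)^{\frac{m+1}{m}}
\end{equation}
for integral cycles is due to Almgren \cite{almgren1986} in $\R^n$, to Schulze \cite{schulze2020} for surfaces in Cartan-Hadamard manifolds, and to OpenAI \cite{openai2} and Lytchak \cite{lytchak} in $\textup{CAT}(0)$ spaces. In $\R^n$, Almgren also treated chains modulo $\nu$, and proved for real coefficients that
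\begin{equation}\label{eq:size}
\Fill(T)\leq\gamma_m\HH^m(\Gamma)^{1/m}\Mass(T).
\end{equation}

The idea of passing through a critical Sobolev inequality on the extremal cycle comes from \cite{openai2}. Sharp inequalities of this kind on submanifolds were then obtained by Case and Mengesha \cite{case-mengesha} in $\R^n$, and related ones by Chen and Ma \cite{chen-ma} in Cartan-Hadamard manifolds. Like \cite{case-mengesha}, we use the second variation argument of Frank and Lieb \cite{frank-lieb}, with test functions in the manner of Hersch \cite{hersch1970} and Heintze \cite{heintze1988}. We apply it to minimizing sequences instead of minimizers, which lets us handle arbitrary weights on arbitrary rectifiable sets.

\begin{note}
Inequality \eqref{eq:main} implies \eqref{eq:almgren}, since $|\theta|\geq1$ for integral cycles, and it implies \eqref{eq:size} by H\"older's inequality. It can be better than both by an arbitrarily large factor. Indeed, let $T\subset\R^n$ consist of a unit sphere with multiplicity $1$ and a disjoint sphere of radius $s$ with multiplicity $j$, where $js^m\to\infty$ and $js^{m+1}\to0$. Then the right sides of \eqref{eq:almgren} and \eqref{eq:size} diverge, while both sides of \eqref{eq:main} converge to the volume of the unit ball. The multiples of a single sphere show that the exponent $m/(m+1)$ of $|\theta|$ cannot be lowered. For $m<n-1$, we have not found \eqref{eq:main} in the literature even when $M=\R^n$ and $G=\Z$.
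\end{note}

\begin{note}
Let $G$ be finite, with $|g|=1$ for $g\neq0$. Then mass is area, and Proposition \ref{prop:discrete} shows that every compactly supported area minimizing chain $S$ of dimension at least $3$ satisfies the isoperimetric inequality of the space form with curvature $k$ and the same dimension as $S$. For $G=\Z_2$ this covers nonorientable solutions of Plateau's problem. For $G=\Z_3$ and $\Z_2\times\Z_2$ it covers soap films with triple and tetrahedral junctions. The results on integral currents mentioned above do not apply to these objects.
\end{note}

\begin{note}
Our test functions use the linear structure of the tangent spaces of $M$. So, unlike \cite{openai2,lytchak}, we do not treat singular $\textup{CAT}(0)$ spaces. Nor do we settle whether minimal submanifolds of $M$ which fail to minimize area satisfy the Euclidean isoperimetric inequality, as Brendle \cite{brendle2021} proved for $M=\R^n$ in codimension at most two.
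\end{note}

\section{Preliminaries}

From now on $m\geq2$ and $K\leq k\leq0$. Let $\sn$ be the solution of $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and set $\cs\coloneqq\sn'$. Then $\cs^2+k\sn^2=1$. A ball of radius $r$ in the $(m+1)$-dimensional space form of curvature $k$ has perimeter and volume
$$
A(r)\coloneqq|S^m|\sn^m(r),\qquad\quad V(r)\coloneqq\int_0^rA(s)\,ds .
$$

Fix $y\in M$. Let $d=d_y$ be the distance from $y$, and let $e(x)\in T_yM$ be the unit vector which points to $x$. The function $q=q_y\coloneqq\int_0^{d}\sn(s)\,ds$ is smooth on $M$. By the comparison theorems of Rauch,
\begin{equation}\label{eq:q}
|\nabla q|^2=\sn^2(d)=2q-kq^2,\qquad \Hess q\geq\cs(d)=1-kq,\qquad \|De\|\leq\frac1{\sn(d)},
\end{equation}
where $\|\cdot\|$ is the operator norm. For $a>0$ with $2+ka>0$, set
$$
v\coloneqq a+q,\qquad \lambda\coloneqq\frac{\sqrt{2a+ka^2}}{v},\qquad
\Phi\coloneqq\left(\lambda\sn(d)\,e,\;1-\frac{(2+ka)\,q}{v}\right).
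$$
These are smooth on $M$ and depend on the pair $(y,a)$. The map $\Phi$ takes values in $T_yM\times\R\simeq\R^{n+1}$.

\begin{lem}\label{lem:balance}
We have $|\Phi|=1$ and $\|D\Phi\|\leq\lambda$. For every probability measure $\nu$ on $M$ with compact support and no atoms, there is a pair $(y,a)$ such that $\int\Phi\,d\nu=0$.
\end{lem}

\begin{proof}
Let $z$ be the last coordinate of $\Phi$. Then $1-z=(2+ka)q/v$ and $1+z=a(2-kq)/v$. So $1-z^2=\lambda^2\sn^2(d)$ by \eqref{eq:q}, and we may write $\Phi=(\sin(\alpha)e,\cos(\alpha))$ where $\alpha$ is a function of $d$. Differentiating $z$ gives $\alpha'\sin(\alpha)=\lambda^2\sn(d)$, or $\alpha'=\lambda$. The last inequality in \eqref{eq:q} now yields $\|D\Phi\|\leq\lambda$.

At each $x\neq y$, $z$ increases strictly from $-1$ to $1$ as $a$ runs through its range. So there is a unique $a(y)$, continuous in $y$, for which $\int z\,d\nu=0$. With this choice, $y\mapsto\int\lambda\sn(d)\,e\,d\nu$ is a continuous vector field on $M$. Geodesic balls are convex, so this field points inward along the boundary of a large ball containing the support of $\nu$. Hence it has a zero.
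\end{proof}

Next we recall what we need about flat chains with coefficients in $G$; see \cite{fleming1966,white1999a,white1999b}. We regard $M$ as isometrically embedded in a Euclidean space, and all chains have compact support. Lipschitz maps push rectifiable chains forward, the homotopy formula holds, and the mass of the image is at most the integral of $|\theta|$ times the Jacobian. We call $G$ \emph{discrete} if its bounded subsets are finite. In that case:
\begin{enumerate}
\item[(i)] every flat chain of finite mass is rectifiable;
\item[(ii)] mass is lower semicontinuous under flat convergence;
\item[(iii)] the cycles with support in a given compact set, and mass at most a given constant, form a compact set in the flat topology.
\end{enumerate}

\begin{lem}\label{lem:fill}
Let $G$ be discrete and $\Omega\subset M$ be a closed geodesic ball. On the $m$-cycles of finite mass supported in $\Omega$, $\Fill\leq C\Mass$ for a constant $C$, and $\Fill$ is continuous in the flat topology.
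\end{lem}

\begin{proof}
The first claim follows by taking cones from the center of $\Omega$. If $T_j\to T$, then $T_j-T=\partial S_j+T_j'$ where $\Mass(S_j)+\Mass(T_j')\to0$. Since $\Omega$ is bi-Lipschitz to a Euclidean ball, it is a Lipschitz retract of the ambient Euclidean space. So we may assume that $S_j$ and the cycles $T'_j$ lie in $\Omega$. Then $|\Fill(T_j)-\Fill(T)|\leq\Mass(S_j)+C\Mass(T_j')\to0$.
\end{proof}

\section{A Mean Curvature Inequality}

In this section $\Gamma\subset M$ is a bounded $m$-rectifiable set, and $\rho$ is a positive function on $\Gamma$ such that the measure $\mu\coloneqq\rho\,\HH^m|_\Gamma$ is finite and nonzero. We write $\nabla^\Gamma$ and $\Div_\Gamma$ for the tangential gradient and divergence, and $X^\perp$ for the normal part of a vector $X$. We assume that there is a bounded measurable function $h\geq0$ on $\Gamma$ such that
\begin{equation}\label{eq:H}
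\int\Div_\Gamma X\,d\mu\leq\int h\,|X^\perp|\,d\mu
\end{equation}
for all smooth vector fields $X$ on $M$. So $h$ bounds the mean curvature of the varifold $(\Gamma,\rho)$. Set
$$
P\coloneqq\frac{h^2}{m^2}+k,\qquad\quad P_+\coloneqq\max\{P,0\}.
$$
For closed submanifolds of $\R^n$ with $\rho=1$, the following is the Fenchel-Willmore-Chen inequality \cite{chen1971}. What matters for us is that $\rho$ does not appear in it.

\begin{prop}\label{prop:willmore}
$\displaystyle\int_\Gamma P_+^{m/2}\,d\HH^m\geq|S^m|$.
\end{prop}

For a pair $(y,a)$ as above, and a smooth function $\psi$ on $M$, set
$$
w\coloneqq v^{1-m/2},\qquad
D(\psi)\coloneqq\int\left(\psi\,w\,(P-\lambda^2)-\frac2m\,v^{-m/2}\langle\nabla^\Gamma\psi,\nabla^\Gamma q\rangle\right)d\mu .
$$

\begin{lem}\label{lem:D}
If $\psi\geq0$ on $\Gamma$, then
$$
D(\psi)\geq\int\psi\,v^{-1-m/2}\left(|(\nabla q)^\perp|-\frac{hv}{m}\right)^2d\mu\geq0.
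$$
\end{lem}

\begin{proof}
Let $X\coloneqq\frac2m\psi v^{-m/2}\nabla q$ and $\eta\coloneqq|(\nabla q)^\perp|$. Then $|\nabla^\Gamma q|^2=\sn^2(d)-\eta^2$. So by \eqref{eq:q},
$$
\Div_\Gamma X-h|X^\perp|\geq\frac2m v^{-m/2}\langle\nabla^\Gamma\psi,\nabla^\Gamma q\rangle
+\psi v^{-1-m/2}\Big(2v\cs(d)-\sn^2(d)+\eta^2-\frac2m hv\eta\Big).
$$
Again by \eqref{eq:q}, $2v\cs(d)-\sn^2(d)=2a+ka^2-kv^2=(\lambda^2-k)v^2$. Hence the expression in the last parentheses equals $(\lambda^2-P)v^2+(\eta-hv/m)^2$. Now integrate and apply \eqref{eq:H}.
\end{proof}

At almost every $y\in\Gamma$ the $m$-dimensional density of $\mu$ is $\rho(y)$. The function $\lambda^2w$ decreases with $d$, while $q\geq d^2/2$ and $q\sim d^2/2$ near $y$. So rescaling by $\sqrt a$ shows that, at these points,
\begin{equation}\label{eq:delta}
\lim_{a\to0}\int\chi\,\lambda^2w\,d\mu=\chi(y)\rho(y)\int_{\R^m}\frac{2\,dx}{(1+|x|^2/2)^{1+m/2}}
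=\frac{2^{1+m/2}|S^{m-1}|}{m}\,\chi(y)\rho(y)
\end{equation}
for every continuous function $\chi$. The integrals on the left are uniformly bounded on any set of points $y$ where $\mu(B(y,s))\leq Cs^m$ for all $s>0$ and a fixed $C$.

When $m\geq3$, set
$$
p\coloneqq\frac{2m}{m-2},\qquad c\coloneqq\frac{m(m-2)}4,\qquad \sigma\coloneqq c\,|S^m|^{2/m},\qquad
E(u)\coloneqq\int\big(|\nabla^\Gamma u|^2+cPu^2\big)\,d\mu .
$$
Then $\sigma$ is the sharp Sobolev constant of $\R^m$, and
\begin{equation}\label{eq:super}
c\,D(\psi)=\int\big(\langle\nabla^\Gamma w,\nabla^\Gamma\psi\rangle+c\,(P-\lambda^2)\,w\psi\big)\,d\mu .
\end{equation}
Choosing $\psi=u^2/w$, we obtain
\begin{equation}\label{eq:hardy}
E(u)-c\int\lambda^2u^2\,d\mu=\int w^2\,|\nabla^\Gamma(u/w)|^2\,d\mu+c\,D(u^2/w)\geq0 .
\end{equation}

\begin{lem}\label{lem:sobolev}
If $m\geq3$, then every smooth function $u$ on $M$ satisfies
$$
E(u)\geq\sigma\left(\int_\Gamma|\sqrt\rho\,u|^p\,d\HH^m\right)^{2/p}.
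$$
\end{lem}

\begin{proof}
Fix $0<\epsilon<1$. Let $Z\subset\Gamma$ be a set of positive measure which is a finite union of disjoint compact sets $Z_i$ with the following properties: $Z_i$ is $(1+\epsilon)$-bi-Lipschitz to a subset of $\R^m$; $\sup_{Z_i}\rho\leq(1+\epsilon)\inf_{Z_i}\rho$; and at all $y\in Z_i$ the density of $\mu$ is $\rho(y)$, and $\mu(B(y,s))\leq C_is^m$ for $s>0$. By rectifiability, such sets $Z$ exhaust $\Gamma$ up to measure zero. Set
$$
\|u\|^p\coloneqq\int_Z|\sqrt\rho\,u|^p\,d\HH^m,\qquad E_\epsilon(u)\coloneqq E(u)+\epsilon\int u^2d\mu,\qquad
Q\coloneqq\inf_{\|u\|=1}E_\epsilon(u).
$$
By \eqref{eq:hardy}, $Q\geq0$. It is enough to show that $Q\geq\sigma/(1+C\epsilon)$ with $C=C(m)$, for we may then let $Z$ exhaust $\Gamma$, and afterwards let $\epsilon\to0$.

First we show that minimizing sequences for $Q$ converge to $0$ in $L^2(\mu)$. Let $\|u\|=1$. By Lemma \ref{lem:balance} there is a pair $(y,a)$ such that the components $\Phi_1,\dots,\Phi_{n+1}$ of $\Phi$ have mean zero with respect to $\nu\coloneqq|\sqrt\rho\,u|^p\,\HH^m|_Z$. So, for $0<s<1/2$,
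$$
\|u(1\pm s\Phi_i)\|^2=1+(p-1)s^2\int\Phi_i^2\,d\nu+O(s^3),
$$
where the error is uniform in $u$. Since $\sum\Phi_i^2=1$ and $\|D\Phi\|\leq\lambda$, we also have
$$
\sum_iE_\epsilon(u\Phi_i)=E_\epsilon(u)+\int u^2\sum_i|\nabla^\Gamma\Phi_i|^2\,d\mu\leq E_\epsilon(u)+m\int\lambda^2u^2\,d\mu .
$$
Add the inequalities $E_\epsilon(u(1\pm s\Phi_i))\geq Q\|u(1\pm s\Phi_i)\|^2$ over $i$ and both signs, and divide by $2s^2$. This gives
\begin{equation}\label{eq:second}
\frac{n+1}{s^2}\big(E_\epsilon(u)-Q\big)+E_\epsilon(u)+m\int\lambda^2u^2\,d\mu\geq\big(p-1-O(s)\big)\,Q .
\end{equation}
Since $m/c=p-2$, \eqref{eq:hardy} yields
$$
m\int\lambda^2u^2\,d\mu\leq(p-2)\Big(E_\epsilon(u)-\epsilon\int u^2\,d\mu\Big).
$$
Now let $u_j$ be a minimizing sequence. Substituting it in \eqref{eq:second}, and letting first $j\to\infty$ and then $s\to0$, we find that $\int u_j^2\,d\mu\to0$.

Next we estimate $E(u)$ from below, again for $\|u\|=1$. Define bounded functions on $Z$ by $f\coloneqq|\sqrt\rho\,u|^{p-1}$ and $g\coloneqq f/\sqrt\rho$. With $p'\coloneqq p/(p-1)=2m/(m+2)$ we have
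$$
\int_Zf^{p'}d\HH^m=\int_Z|u|\rho\,g\,d\HH^m=1.
$$
For fixed $a$, integrate over the center $y$ to obtain the following functions on $M$:
$$
W\coloneqq\int_Zw_{y}\,g(y)\,d\HH^m(y),\quad
F\coloneqq c\int_Z\lambda_{y}^2w_{y}\,g(y)\,d\HH^m(y),\quad
U\coloneqq\int_Z\frac{g(y)\,d\HH^m(y)}{(d_y^2/2)^{m/2-1}} .
$$
Then $W$ is smooth and $0<W\leq U$. The function $U$ does not depend on $a$, and it is continuous because $\HH^m(Z\cap B(x,s))=O(s^m)$ uniformly in $x$. By Lemma \ref{lem:D} and \eqref{eq:super},
$$
\int\big(\langle\nabla^\Gamma W,\nabla^\Gamma\psi\rangle+cPW\psi\big)\,d\mu\geq\int F\psi\,d\mu
$$
for $\psi\geq0$. Take $\psi=u^2/W$, and note that $\langle\nabla^\Gamma W,\nabla^\Gamma\psi\rangle\leq|\nabla^\Gamma u|^2$. By the Cauchy-Schwarz inequality,
$$
E(u)\geq\int\frac{u^2F}{W}\,d\mu\geq\frac{\big(\int|u|F\,d\mu\big)^2}{\int UF\,d\mu}.
$$
By \eqref{eq:delta} and dominated convergence, $\int\chi F\,d\mu$ tends to $2^{m/2-1}(m-2)|S^{m-1}|\int_Z\chi\rho g\,d\HH^m$ as $a\to0$. Applying this to $\chi=|u|$ and $\chi=U$, we obtain
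\begin{equation}\label{eq:I}
E(u)\geq\frac{(m-2)|S^{m-1}|}{I(f)},\qquad
I(f)\coloneqq\iint_{Z\times Z}\sqrt{\frac{\rho(x)}{\rho(y)}}\;\frac{f(x)f(y)}{d(x,y)^{m-2}}\,d\HH^md\HH^m.
\end{equation}

The sharp Hardy-Littlewood-Sobolev inequality \cite{lieb1983}, in the case dual to the Sobolev inequality, states that
$$
\iint_{\R^m\times\R^m}\frac{f(x)f(y)}{|x-y|^{m-2}}\,dx\,dy\leq\frac{(m-2)|S^{m-1}|}{\sigma}\left(\int_{\R^m}|f|^{p'}dx\right)^{2/p'}.
$$
We apply it on each $Z_i$ by means of the bi-Lipschitz chart. Since $p'<2$, we have $\sum_i(\int_{Z_i}f^{p'})^{2/p'}\leq1$. The kernel of $I$ is bounded on $Z_i\times Z_l$ for $i\neq l$. So
$$
I(f)\leq(1+C\epsilon)\,\frac{(m-2)|S^{m-1}|}{\sigma}+C_Z\left(\int_Zf\,d\HH^m\right)^2 .
$$
Finally, $\sqrt\rho\,u_j$ is bounded in $L^p(Z)$ and tends to $0$ in $L^2(Z)$. Hence the corresponding functions $f_j$ tend to $0$ in $L^1(Z)$, and \eqref{eq:I} gives $Q\geq\sigma/(1+C\epsilon)$.
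\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:willmore}]
For $m\geq3$, let $u=1$ in Lemma \ref{lem:sobolev}. With norms taken with respect to $\HH^m|_\Gamma$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
|S^m|^{2/m}\,\|\rho\|_{m/(m-2)}\leq\int_\Gamma P\rho\,d\HH^m\leq\|P_+\|_{m/2}\,\|\rho\|_{m/(m-2)}.
\end{equation}
For $m=2$ we argue as in \cite{li-yau,schulze2020}. The inequality $D(1)\geq0$ and \eqref{eq:delta} show that $4\pi\rho(y)\leq\int P\,d\mu$ for almost every $y$. So \eqref{eq:holder} holds again, with $m/(m-2)=\infty$. In both cases the middle term is finite, since $P$ is bounded. So the norm of $\rho$ is finite and may be canceled.
\end{proof}

The next observation will be used only for the case of equality.

\begin{lem}\label{lem:sphere}
Suppose that $\rho$ is constant, $h=m\cs(R)/\sn(R)$, and $\HH^m(\Gamma)=A(R)$ for some $R>0$. Then almost all of $\Gamma$ lies in a geodesic sphere of radius $R$.
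\end{lem}

\begin{proof}
Here $P=1/\sn^2(R)$. Suppose first that $m\geq3$. Then constant functions give equality in Lemma \ref{lem:sobolev}. The derivation of \eqref{eq:second} applies to the normalized constant $u$, with $\epsilon=0$, $Z=\Gamma$, and $Q=E(u)$. Letting $s\to0$, we obtain $c\int\lambda^2u^2d\mu\geq E(u)$ for a pair $(y,a)$ with $\int\Phi\,d\mu=0$. So by \eqref{eq:hardy}, $\nabla^\Gamma q=0$ and $D(1/w)=0$. Since $D$ is a positive functional, it vanishes identically. Thus $\lambda^2=P$ almost everywhere, and so $d$ is constant on $\Gamma$. The last coordinate of $\Phi$ is then constant with mean zero. Hence $\lambda\sn(d)=1$, which means that $d=R$.

Now let $m=2$. For almost every $y\in\Gamma$, \eqref{eq:delta} shows that $D(1)\to0$ as $a\to0$. Lemma \ref{lem:D} and Fatou's lemma then give $|(\nabla q)^\perp|=hq/2$, or $|\nabla^\Gamma q|^2=2q-Pq^2$. Since $D$ is positive, $D(q)\to0$ as well. So
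$$
0=\int\Big(Pq-\frac{|\nabla^\Gamma q|^2}{q}\Big)d\mu=2\int(Pq-1)\,d\mu ,
$$
that is, $q_y$ has mean $\sn^2(R)$ over $\Gamma$. Let $o\in M$ minimize $y\mapsto\int q_y\,d\mu$, and let $d$, $e$, and $q$ now be centered at $o$. Then $\int\sn(d)\,e\,d\mu=0$. Comparison with the law of cosines in curvature $k$ gives
$$
q_y(x)\geq q(x)+q(y)-k\,q(x)q(y)-\sn(d(x))\sn(d(y))\,\langle e(x),e(y)\rangle .
$$
Define $R'$ so that the mean of $q$ over $\Gamma$ is $\int_0^{R'}\sn(s)\,ds$. Averaging the last inequality over $x$ and $y$ yields $\sn^2(R)\geq\sn^2(R')$. On the other hand, $\sn(d)=\sqrt{2q-kq^2}$ is a strictly concave function of $q$. So \eqref{eq:H} with $X=\nabla q$, together with Jensen's inequality, gives $2\cs(R')\leq h\sn(R')$, or $R'\geq R$. Hence $R'=R$ and equality holds in Jensen's inequality. So $d=R$ almost everywhere.
\end{proof}

\section{Proof of the Main Result}

We now prove the general form of Theorem \ref{thm:main}.

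\begin{thm}\label{thm:main2}
Let $T\neq0$ be a Lipschitz $m$-cycle, with $m\geq2$ and coefficients in $G$, in a Cartan-Hadamard manifold with $K\leq k\leq0$. Let $r\colon\Gamma\to(0,\infty)$ be any measurable function such that
\begin{equation}\label{eq:kraft}
\int_\Gamma\frac{d\HH^m}{A(r)}\leq1 .
\end{equation}
Then
\begin{equation}\label{eq:main2}
\Fill(T)\leq\int_\Gamma|\theta|\,\frac{V(r)}{A(r)}\,d\HH^m .
\end{equation}
If equality holds, then up to a null set $|\theta|$ is constant and $\Gamma$ is the boundary of a totally geodesic round $(m+1)$-ball of constant curvature $k$.
\end{thm}

To deduce Theorem \ref{thm:main}, let $k=0$, so that $V(r)/A(r)=r/(m+1)$, and set
$$
r\coloneqq|\theta|^{-\frac1{m+1}}\left(\frac1{|S^m|}\int_\Gamma|\theta|^{\frac m{m+1}}\,d\HH^m\right)^{1/m}.
$$
Then equality holds in \eqref{eq:kraft}, and \eqref{eq:main2} becomes \eqref{eq:main}. For general $k$, a constant $r$ yields $\Fill(T)\leq\Mass(T)V(R)/A(R)$, where $A(R)=\HH^m(\Gamma)$.

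We begin by expressing the best choice of $r$ through a family of norms on $G$. For $\tau>0$ and $t\geq0$, let
$$
\phi_\tau(t)\coloneqq\inf_{r>0}\frac{tV(r)+\tau}{A(r)} .
$$
This function of $t$ is concave, increasing, unbounded, and vanishes only at $0$. So $\phi_\tau(|\cdot|)$ is a norm on $G$. To find where the infimum is attained, set $b\coloneqq A^2/A'-V$. Then $b(0)=0$ and $b'=A/(m\cs^2)$. Since $m\geq2$, it follows that $b$ increases from $0$ to $\infty$. The derivative of $(tV+\tau)/A$ has the sign of $tb-\tau$. So for $t>0$ the infimum is attained at a single point $r_\tau(t)$, and
\begin{equation}\label{eq:phi}
b(r_\tau(t))=\frac\tau t,\qquad\quad
\frac{t}{\phi_\tau(t)}=m\,\frac{\cs(r_\tau(t))}{\sn(r_\tau(t))},\qquad\quad
\frac{\partial\phi_\tau(t)}{\partial\tau}=\frac1{A(r_\tau(t))}.
\end{equation}

Let $T$ be a rectifiable $m$-cycle of finite mass for which $|\theta|$ is bounded away from $0$. This holds if $G$ is discrete. It also holds if $T$ is a Lipschitz cycle, since then $\theta$ takes finitely many values. Define
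$$
\N(T)\coloneqq\sup_{\tau>0}\left(\int_\Gamma\phi_\tau(|\theta|)\,d\HH^m-\tau\right)\geq0 .
$$
By the definition of $\phi_\tau$, the right side of \eqref{eq:main2} is at least $\N(T)$ whenever $r$ satisfies \eqref{eq:kraft}. By concavity, $\tau/A(r_\tau(|\theta|))\leq\phi_\tau(|\theta|)\leq C_\tau|\theta|$. So, if $T\neq0$, the integral of $1/A(r_\tau(|\theta|))$ is finite, and it decreases strictly and continuously from $\infty$ to $0$ as $\tau$ grows. Hence by \eqref{eq:phi} the supremum is attained at the unique $\tau=\tau(T)$ such that
\begin{equation}\label{eq:tau}
\int_\Gamma\frac{d\HH^m}{A(r_T)}=1,\qquad\text{where}\quad r_T\coloneqq r_{\tau}(|\theta|).
\end{equation}
For $r=r_T$ the right side of \eqref{eq:main2} equals $\N(T)$. Thus \eqref{eq:main2} holds for all admissible $r$ if and only if $\Fill(T)\leq\N(T)$. For $\delta\geq0$, set
$$
\Psi_\delta(T)\coloneqq\Fill(T)-\N(T)-\delta\,\Mass(T)^2 .
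$$

\begin{lem}\label{lem:variation}
Suppose that $T\neq0$ and $\Psi_\delta(f_\#T)\leq\Psi_\delta(T)$ for every diffeomorphism $f$ of $M$. Then \eqref{eq:H} holds with
$$
\rho\coloneqq\phi_{\tau(T)}(|\theta|)+2\delta\,\Mass(T)\,|\theta|,\qquad\quad h\coloneqq\frac{|\theta|}{\rho}.
$$
\end{lem}

\begin{proof}
We may assume that $X$ has compact support. Let $f_s$, $s\geq0$, be the flow of $-X$, and set $T_s\coloneqq(f_s)_\#T$. The Jacobian of $f_s$ on $\Gamma$ is $J_s=1-s\Div_\Gamma X+O(s^2)$, uniformly. So \eqref{eq:tau} shows that $\tau_s\coloneqq\tau(T_s)$ tends to $\tau\coloneqq\tau(T)$ as $s\to0$. Using $\tau_s$ as a competitor in the definition of $\N(T)$, we have
$$
\N(T)-\N(T_s)\geq\int_\Gamma\phi_{\tau_s}(|\theta|)(1-J_s)\,d\HH^m=s\int_\Gamma\phi_\tau(|\theta|)\Div_\Gamma X\,d\HH^m+o(s).
$$
Also, $\Mass(T)^2-\Mass(T_s)^2=2s\,\Mass(T)\int_\Gamma|\theta|\Div_\Gamma X\,d\HH^m+o(s)$. The chain swept out by the flow fills $T_s-T$, and therefore
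$$
\Fill(T)-\Fill(T_s)\leq s\int_\Gamma|\theta|\,|X^\perp|\,d\HH^m+o(s).
$$
Substituting these in $\Psi_\delta(T)-\Psi_\delta(T_s)\geq0$ yields \eqref{eq:H}.
\end{proof}

For discrete groups, the inequality holds for all cycles of finite mass.

\begin{prop}\label{prop:discrete}
If $G$ is discrete, then \eqref{eq:kraft} implies \eqref{eq:main2} for every compactly supported $m$-cycle of finite mass.
\end{prop}

\begin{proof}
Suppose that $\Fill(T_0)>\N(T_0)$. Choose $\delta>0$ with $\Psi_\delta(T_0)>0$, and a closed geodesic ball $\Omega$ containing the support of $T_0$. We maximize $\Psi_\delta$ over the cycles of finite mass supported in $\Omega$. By Lemma \ref{lem:fill}, $\Psi_\delta\leq C\Mass-\delta\Mass^2$. So a maximizing sequence has bounded mass, and by (iii) we may assume that it converges to a cycle $T$, which is rectifiable by (i). Since $\phi_\tau(|\cdot|)\leq C_\tau|\cdot|$ on $G$, the sequence also converges in the flat topology defined by the norm $\phi_\tau(|\cdot|)$. Applying (ii) to these norms shows that $\N$ is lower semicontinuous. The same is true of $\Mass$, while $\Fill$ is continuous by Lemma \ref{lem:fill}. Hence $T$ is a maximizer, and $T\neq0$ because $\Psi_\delta(T)>0$.

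Let $\pi\colon M\to\Omega$ be the nearest point projection. It is $1$-Lipschitz, and so it does not increase $\Mass$, $\N$, or $\Fill$. Let $T_s$ be as in the proof of Lemma \ref{lem:variation}. Since $T-\pi_\#T_s=\pi_\#(T-T_s)$,
$$
0\leq\Psi_\delta(T)-\Psi_\delta(\pi_\#T_s)\leq\Fill(T-T_s)+\N(T_s)-\N(T)+\delta\big(\Mass(T_s)^2-\Mass(T)^2\big).
$$
The estimates in that proof bound exactly the terms on the right. So its conclusion holds for $T$. The function $h$ is bounded by $1/(2\delta\Mass(T))$. Since $\delta>0$, \eqref{eq:phi} gives the strict inequality $h<m\cs(r_T)/\sn(r_T)$, and so $P_+<1/\sn^2(r_T)$. Thus by \eqref{eq:tau},
$$
\int_\Gamma P_+^{m/2}\,d\HH^m<\int_\Gamma\frac{d\HH^m}{\sn^m(r_T)}=|S^m|,
$$
which contradicts Proposition \ref{prop:willmore}.
\end{proof}

It remains to pass to arbitrary groups and to examine the case of equality.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
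Let $G'\subset G$ be the subgroup generated by the finitely many coefficients of the simplices of $T$, and let $\ell$ be the corresponding word length. For $\epsilon>0$, the group $G'$ with the norm $|\cdot|+\epsilon\ell$ is discrete, and $T$ is a cycle over this group. The inclusion into $G$ does not increase norms. So it carries fillings of $T$ to fillings of no greater mass. By Proposition \ref{prop:discrete},
$$
\Fill(T)\leq\int_\Gamma\big(|\theta|+\epsilon\,\ell(\theta)\big)\frac{V(r)}{A(r)}\,d\HH^m .
$$
Since $\theta$ takes finitely many values, $\ell(\theta)\leq C|\theta|$. Letting $\epsilon\to0$, we obtain \eqref{eq:main2}.

Now suppose that equality holds in \eqref{eq:main2}. Then $\Fill(T)=\N(T)$, while $\Psi_0\leq0$ on all Lipschitz cycles. So Lemma \ref{lem:variation} applies with $\delta=0$. The resulting $h$ is bounded, and by \eqref{eq:phi},
$$
P=\frac1{\sn^2(r_T)},\qquad\quad\rho=\phi_\tau(|\theta|)=\frac{\tau\sn(r_T)}{m\cs(r_T)\,b(r_T)}.
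$$
By \eqref{eq:tau}, equality holds throughout \eqref{eq:holder}. We claim that $|\theta|$ is constant almost everywhere. If $m=2$, then $\rho=\|\rho\|_\infty$, and the claim follows since $\phi_\tau$ is strictly increasing. If $m\geq3$, then equality in H\"older's inequality shows that $\rho\sn^{m-2}(r_T)$ is constant. Up to a constant factor, this is the quotient of $\sn^{m-1}/\cs$ by $b$, evaluated at $r_T$. Both functions vanish at $0$, and the quotient of their derivatives is a positive multiple of $(m-1)/\sn^2-(m-2)k$, which is strictly decreasing. So their quotient is strictly decreasing too. Hence $r_T$ is constant, and so is $|\theta|$, as claimed.

Write $R\coloneqq r_T$ and $t\coloneqq|\theta|$. Then $\HH^m(\Gamma)=A(R)$ and $\Fill(T)=tV(R)$. By Lemma \ref{lem:sphere}, we may assume that $\Gamma=\exp_o(R\,\Gamma_0)$ for a point $o\in M$ and a set of unit vectors $\Gamma_0\subset T_oM$. Set $\Gamma_s\coloneqq\exp_o(s\,\Gamma_0)$ for $0<s\leq R$. By Rauch's theorem, the radial projection $\Gamma\to\Gamma_s$ multiplies lengths by at most $\sn(s)/\sn(R)$. So the cone $S$ over $T$ with vertex $o$ satisfies
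$$
\Mass(S)=t\int_0^R\HH^m(\Gamma_s)\,ds\leq tV(R)=\Fill(T).
$$
It follows that $S$ minimizes mass, and that the radial projections are homotheties with ratio $\sn(s)/\sn(R)$ on almost all tangent planes of $\Gamma$. Letting $s\to0$, we find that $\HH^m(\Gamma_0)=|S^m|$.

Since $S$ minimizes mass and its multiplicity has constant norm, its underlying set is a stationary varifold in the open ball $B(o,R)$. The tangent cone of this varifold at $o$ is the cone over $\Gamma_0$, which has density $1$ at its vertex. By the monotonicity formula \cite{allard1972}, this cone is an $(m+1)$-plane. So, up to null sets, $\Gamma_0$ is a great sphere and $\Gamma$ bounds a smooth minimal ball $\Sigma$. The induced metric of $\Sigma$ is $ds^2+\sn^2(s)\,g_{S^m}$, which has constant curvature $k$. By the Gauss equation, the scalar curvature of $\Sigma$ is at most $m(m+1)k$ minus the squared norm of its second fundamental form. Thus $\Sigma$ is totally geodesic.
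\end{proof}

\end{document}
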